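\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{hyp}[subsubsection]{Hypothesis}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\Qbar}{\overline{\Q}}\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\rhobar}{\overline\rho}\newcommand{\tF}{\widetilde F}
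\newcommand{\hG}{\widehat G}\newcommand{\hT}{\widehat T}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Bun}{Bun}

\title[Integral cohomology and change of signature]
{Integral cohomology of unitary Shimura varieties, and the
Jacquet--Langlands correspondence between signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an integral form of Kottwitz's description of the cohomology
of compact unitary Shimura varieties, at arbitrary level and weight.
For $p>n$ and under an irreducibility hypothesis, the cohomology is the
tensor product of the expected Galois representation with a Hecke
module that does not depend on the signature. In even dimension this
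module is the space of forms on the definite unitary group. We also
prove a version for a class of Eisenstein ideals, which matches torsion
in different degrees on varieties of different dimensions. The proofs
detect torsion by means of characteristic zero forms at an auxiliary level.
\end{abstract}

\maketitle

This paper determines how the integral cohomology of a compact unitary
Shimura variety depends on its signature. Let $F$ be a CM field, with
Galois closure $\tF$ and CM type $\Sigma$. Consider a family of unitary
groups in $n\ge2$ variables that agree at the finite places, with
varying signatures $(a_\tau,n-a_\tau)_{\tau\in\Sigma}$. Their Shimura
varieties $X_a(K)$ have dimension $d_a=\sum_\tau a_\tau(n-a_\tau)$. For
an $n$-dimensional representation $\rho$ of $G_F$, define a
representation of $G_{\tF}$ by
\[r_a(\rho)=\bigotimes_{\tau\in\Sigma}
\bigl(\wedge^{a_\tau}\rho^\tau\otimes\epsilon^{a_\tau(a_\tau-1)/2}\bigr).\]
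Our main result is as follows.

\begin{ithm}\label{thmA}
Let $p>n$, and let $\m$ be a maximal ideal of the Hecke algebra whose
Galois representation $\rhobar$ is absolutely irreducible on
$G_{\tF(\zeta_p)}$. Then $\rhobar$ lifts to a representation
$\rho:G_F\to\GL_n(\T_\m)$, and there are $\T_\m$-modules $M^i(K,L)$,
independent of $a$, with Hecke- and $G_{\tF}$-equivariant isomorphisms
\[H^{d_a+i}(X_a(K)_{\Qbar},\cF_L)_\m\cong r_a(\rho)\otimes_{\T_\m}M^i(K,L)\]
for all $i\in\Z$, all admissible signatures $a$, and all coefficient
systems $(K,L)$. These isomorphisms are natural in $(K,L)$.
\end{ithm}

(The definitions are in \S\ref{subsec:setup}. Admissibility is a parity
condition together with a condition ensuring compactness.) There is no
restriction on the level or the weight at $p$, or on the ramification
of $p$ in $F$. When the $d_a$ are even, for instance when $n$ is odd,
the family contains a definite group. Write $\cS(K,L)$ for its space of
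algebraic modular forms.

\begin{ithm}\label{thmB}
In the situation of Theorem~\ref{thmA}, suppose that $d_a$ is even.
Then the localised cohomology vanishes outside degree $d_a$, and
\[H^{d_a}(X_a(K)_{\Qbar},\cF_L)_\m\cong r_a(\rho)\otimes_{\T_\m}\cS(K,L)_\m.\]
The same holds for completed cohomology, equivariantly for $G(\Q_p)$.
\end{ithm}

At Eisenstein ideals there can be torsion in many degrees. Suppose that
$\rhobar=\bigoplus_{j\in J}\rhobar_j$ with the $\rhobar_j$ absolutely
irreducible and distinct, and define $j\mapsto j'$ by
$\rhobar_j^c\cong\rhobar_{j'}^\vee\otimes\omega^{1-n}$. Let $\mathsf X$ be
the quotient of $\Z^J$ by the elements $[j]+[j']$. This is the
character group of the centraliser of the parameter $\rhobar$. For $F$
imaginary quadratic, let $r_a(\rhobar)_\theta$ be the sum of the
summands $\bigotimes_j\wedge^{a_j}\rhobar_j\otimes\omega^{a(a-1)/2}$ of
$r_a(\rhobar)$ for which $(a_j)$ has class $\theta\in\mathsf X$.

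\begin{ithm}\label{thmC}
Suppose that $F$ is imaginary quadratic, that $p>n$, and that the
groups come from an algebra which is a division algebra at some finite
place not dividing $p$. Suppose that $\rhobar(\gamma_0^2)$ has distinct
eigenvalues for some $\gamma_0\in G_\Q\setminus G_F$, and that $\rhobar$
is not isomorphic to its twist by a non-trivial character of
$\Gal(F(\zeta_p)/F)$. Then there are Hecke modules $M^i_\theta(K,L)$,
independent of $a$, with natural Hecke-equivariant isomorphisms
\[H^{d_a+i}(X_a(K)_{\Qbar},\cF_L)_\m\cong
\bigoplus_{\theta\in\mathsf X}M^i_\theta(K,L)^{\oplus\dim r_a(\rhobar)_\theta}\]
for all admissible $a$. In the Grothendieck group of finite
$G_F$-modules, the left side equals
$\sum_\theta\operatorname{length}(M^i_\theta(K,L))\,[r_a(\rhobar)_\theta]$.
\end{ithm}

For $p>2n+1$ this covers the eigensystem of the trivial representation.

\smallskip
{\bf Application to Serre weights.}
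Emerton and Gee \cite{EG} used a vanishing theorem to carry results on
the weight part of Serre's conjecture from $U(3)$ to $U(2,1)$, for
$\rhobar$ irreducible and sufficiently regular at $p$.
Theorem~\ref{thmB} gives such a transfer in every rank, with no
condition at $p$. The Serre weights of $\rhobar$ on $X_a$ and on the
definite group agree at each tame level, and their multiplicities
differ by the factor $\dim r_a(\rhobar)$. Moreover, the representations
of $G(\Q_p)$ on Hecke eigenspaces, which are the candidates for the
mod~$p$ and $p$-adic local Langlands correspondences, do not depend on
the signature once the Galois factor is removed.

\smallskip
{\bf Relationship with the conjectures of Arthur and Kottwitz.}
In characteristic zero, these conjectures \cite{Art,Kot} express the
cohomology in terms of $r_a$ and of multiplicity spaces indexed by the
characters of a centraliser. Emerton and Gee suggest that Arthur's
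picture has a mod~$p$ analogue, and ask in particular whether the Galois
representations in mod~$p$ cohomology are those predicted by the Hecke
eigenvalues. Theorems~\ref{thmA} and~\ref{thmC} answer this question
under their hypotheses, and give the multiplicity formula degree by
degree. They are also in line with the conjecture \cite{Zhu} that a
single sheaf on a stack of Galois representations governs all signatures.

Some questions remain open here. Our isomorphisms are not canonical.
We do not treat all Eisenstein ideals. When $d_a$ is odd we do not prove
that $M^i=0$ for $i\ne0$, although this follows from \cite{CS,Kos,YZ} if
$\m$ is generic.

\smallskip
{\bf Auxiliary primes.}
The varieties $X_a$ are related by isogenies in characteristic
$\ell\ne p$, so each $\ell$ provides operators between their cohomology
groups (Section~\ref{sec:operators}). Geometry does not tell us how the
operators at different primes interact with each other or with the
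global Galois group. We show in Section~\ref{sec:detect} that every
relation among them can be checked on finitely many characteristic
zero forms with large monodromy, at an auxiliary level. In
Section~\ref{sec:main} the theorems then become statements about
idempotents in an order in a product of matrix algebras.
Section~\ref{sec:group} contains the group theory that we need.

\smallskip
{\bf Remarks on earlier work.}
Vanishing for generic $\m$ is due to Caraiani--Scholze \cite{CS},
Koshikawa \cite{Kos} and Yang--Zhu \cite{YZ}. For signature $(1,n-1)$,
see also Boyer \cite{Boy}, and for the tensor decomposition in the case
of curves see Scholze \cite{Sch}. These results concern one signature at
a time. Operators between signatures, parametrised by equivariant
functions on a coset of the $L$-group, were introduced by Xiao--Zhu
\cite{XZ}. Their formulation through Igusa stacks is developed by van
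Hoften--Sempliner \cite{vHS}; Lemma~\ref{lem:exotic} is a PEL instance of
it, and we claim no novelty for \S\S\ref{subsec:igusa}--\ref{subsec:ops}.
These constructions take place at one prime. For $n$ odd and signature
$(1,n-1)$, under conditions on a Frobenius element, they were used in
\cite[\S6]{LTXZZ} to identify integral Tate classes with definite forms.

Proposition~\ref{prop:kill} follows the method of \cite{Kos}; a related
quantitative statement appears in \cite{AHTW}. The auxiliary levels are
of the kind used in the Taylor--Wiles method and in \cite{Tay}, and
Lemma~\ref{lem:depth} is a depth argument in the spirit of \cite{CG}. We
use the endoscopic classification \cite{Mok,KMSW}, whose remaining
inputs are supplied by \cite{AGIKMS,HD}.

\smallskip
{\bf Conventions.}
Number fields lie in $\Qbar\subset\mathbb C$, and $c$ is complex
conjugation. Frobenius elements are geometric. The $p$-adic cyclotomic
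character is $\epsilon$, and its reduction is $\omega$. We fix
$\Qpbar\cong\mathbb C$ and assume throughout that $p>n$. The ring $\cO$
is the ring of integers of a finite extension of $\Q_p$, with
uniformiser $\varpi$. Its residue field $k$ contains $\F_{p^2}$ and all
eigenvalues of the image of $\rhobar$. We set
$\rho^\tau(\gamma)=\rho(\tilde\tau^{-1}\gamma\tilde\tau)$, where
$\tilde\tau\in G_\Q$ extends $\tau$.

\section{Operators on integral cohomology}\label{sec:operators}

\subsection{The Shimura varieties}\label{subsec:setup}
Let $D$ be a central simple $F$-algebra of degree $n$ with a positive
involution. We assume that $D$ is a division algebra or that
$F^+\neq\Q$. Let $W$ be a free hermitian $D$-module of rank one, and let
$G$ be its unitary group, regarded as a group over $\Q$.

Let $a\in\{0,\dots,n\}^\Sigma$. A hermitian module $W_a$ of signature
$(a_\tau,n-a_\tau)$ with $W_a\otimes\A^\infty\cong W\otimes\A^\infty$
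exists exactly when $\sum a_\tau$ has the same parity as for $W$. We fix
these isometries. We call $a$ \emph{admissible} if $W_a$ exists, and
either $D$ is a division algebra or some $a_\tau$ lies in $\{0,n\}$.

The dual group is $\hG=\prod_{\tau\in\Sigma}\GL(V_\tau)$ with
$V_\tau=\cO^n$, and ${}^LG=\hG\rtimes\Gal(\tF/\Q)$. Let $\hT$ be the
diagonal torus. Put
\[V_a=\bigotimes_\tau\wedge^{a_\tau}V_\tau,\qquad
V=\bigoplus_{a\text{ admissible}}V_a.\]
Let $X_a(K)$ be the Shimura variety over $\tF$ attached to $U(W_a)$ and
$h(z)_\tau=\operatorname{diag}((z/\bar z)^{\pm1}1_{a_\tau},1_{n-a_\tau})$.
The sign is fixed so that the representation of $\hG$ in Kottwitz's
conjecture is $V_a$. For admissible $a$ this variety is projective. Its
tower has the same geometric connected components as that of the
corresponding similitude group, which is the group used in \cite{EG}.

Fix a finite set $S$ of primes containing $2$, $p$ and all primes where
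these data ramify. For $\ell\notin S$ let $K_\ell$ be the stabiliser of a
self-dual lattice. A \emph{coefficient system} $(K,L)$ consists of a
neat level $K=K_SK^S$ and a finite $\cO$-module $L$ (finite as a set)
with a smooth action of $K_S$. It defines local systems $\cF_L$, and we put
\[H^i_a(K,L)=H^{d_a+i}(X_a(K)_{\Qbar},\cF_L),\qquad
H^i(K,L)=\bigoplus_aH^i_a(K,L).\]
We write $1_a$ for the projection to the summand indexed by $a$.
\emph{Natural} means compatible with maps of the modules $L$, with
pull-back along elements of $G(\Q_S)$, and with trace maps. Natural
statements pass in the limit to finitely generated $L$.

Let $\T^S$ be the spherical Hecke algebra over $\cO$ away from $S$. Let
$\m\subset\T^S$ be a maximal ideal with residue field $k$ occurring in
some $H^*(K,L)$. We suppose given a semisimple $\rhobar:G_F\to\GL_n(k)$
associated to $\m$: it is unramified outside $S$, and at the places $w$
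outside $S$ that split over $F^+$ the characteristic polynomial of
Frobenius is the Hecke polynomial. Finally, $\T_\m$ is the inverse limit
of the images of $\T^S$ acting on finite sums of the $H^*(K,L)_\m$.

\subsection{Igusa stacks}\label{subsec:igusa}
Let $T\subset\operatorname{Res}_{F/\Q}\mathbb G_m$ be the torus of
elements with norm in $\mathbb G_m$. The $(F\times D)$-module
$F\oplus W_a$ underlies a PEL datum of type A with group
$T\times U(W_a)$. Fix a neat level for $T$, maximal outside $S$. The
Shimura variety of this datum is $X_a\times Z$, where $Z$ is a torsor
under a finite quotient $A_T$ of $T(\A^\infty)$ and does not depend on
$a$. The moduli problem of pairs $(A_0,A)$ is a disjoint union of copies
of this variety. We select one copy by fixing the $T(\A^\infty)$-orbit
of $A_0$.

Fix $\ell\notin S$ and a place of $\Qbar$ above it, and let
$\Lambda=\cO/\varpi^m$. Let $\Bun$ be the stack of
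$(T\times G)_{\Q_\ell}$-bundles on the Fargues--Fontaine curve, over
$\overline\F_\ell$, and let $\Bun_a$ be the open substack bounded by the
signature $a$. We recall the following facts, which are elementary when
$d_a=0$.
\begin{enumerate}
\item[(a)] The Igusa stack $\cI_a$ is the v-stackification of the
prestack sending $(R,R^+)$ to the groupoid of points of the integral
moduli problem over $R^+/\varpi_R$, with quasi-isogenies as morphisms.
Here $\varpi_R$ is a pseudo-uniformiser. Dieudonn\'e theory defines
$q:\cI_a\to\Bun_a$, and the pull-back of $q$ along the Beauville--Laszlo
cover by the flag variety is the Hodge--Tate period map
\cite[Thm.~1.3]{Zha}.
\item[(b)] The shift by $d_a$ of the cohomology of $X_a\times Z$ at
infinite level at $\ell$, with coefficients $\Lambda(d_a/2)$, is
$i_1^*T_{\chi_0\boxtimes V_a}Rq_*\Lambda$. Here $\chi_0$ is a character
of the dual torus of $T$, independent of $a$. The identification is
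equivariant for the $\ell$-adic group and the Weil group
\cite[Thm.~IV]{DHKZ}. It is obtained from (a) by base change, so it is
functorial in the level away from $\ell$ and in local systems defined
by that level.
\item[(c)] The stalk of $Rq_*\Lambda$ at $b$ is the cohomology of the
Igusa variety attached to $b$ \cite[\S4.4]{CS}.
\end{enumerate}

The level structures away from $\ell$ do not involve $a$. So all the
$\cI_a$ are full substacks of the stack obtained by omitting the
signature condition. Let $\cI$ be their union.

\begin{lemma}\label{lem:exotic}
The preimage of $\Bun_a$ in $\cI$ is $\cI_a$.
\end{lemma}
\begin{proof}
The period map is proper. It is surjective because all Newton strata
are non-empty \cite{VW}. Hence $\cI_a\to\Bun_a$ is a v-cover.

Let $x$ be a point of $\cI$ lying over $\Bun_a$. Working v-locally, we
can find a point $y$ of $\cI_a$ with $q(x)\cong q(y)$, and we can assume
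that both come from abelian schemes $A_x,A_y$ over $R^+/\varpi_R$. By
the full faithfulness of Dieudonn\'e theory (\cite[Thm.~A]{SW}, in the
form used in \cite{Zha}), the isomorphism comes from a quasi-isogeny
$A_y[\ell^\infty]\to A_x[\ell^\infty]$. It respects the endomorphisms,
and the polarisations up to a scalar. There is therefore an abelian
scheme $A'$, related to $A_x$ by an $\ell$-power quasi-isogeny, with
$A'[\ell^\infty]=A_y[\ell^\infty]$. After scaling by a power of $\ell$,
its polarisation is prime to $\ell$. Its Lie algebra is that of $A_y$,
so it has signature $a$. Thus $x$ lies in $\cI_a$.
\end{proof}

\subsection{Operators at an unramified prime}\label{subsec:ops}
For $\sigma\in\Gal(\tF/\Q)$, let $\cC_\sigma$ be the $\cO$-algebra of
morphisms $\hG\sigma\to\End(V)$ that are equivariant for conjugation by
$\hG$. In the next statement the level is $K_\ell$ at $\ell$ and is
arbitrary elsewhere.

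\begin{prop}\label{prop:ops}
Let $\gamma\in G_\Q$ be a Frobenius element at $\ell\notin S$, whose
image $\sigma\in\Gal(\tF/\Q)$ has order $f$. Then $\cC_\sigma$ acts on
$\bigoplus_aR\Gamma(X_a(K')_{\Qbar},\cO)[d_a]$ in $D(\cO[K/K'])$, for $K'$
normal in $K$, and compatibly on the $H^*(K,L)$. These actions are
natural and commute with all Hecke operators. Moreover:
\begin{enumerate}
\item the projection onto $V_a$ acts as $1_a$;
\item a scalar-valued function acts as the Hecke operator at $\ell$ with
that Satake transform;
\item the function $g\mapsto g^f|_{V_a}$ acts as $\ell^{-fd_a/2}\gamma^f1_a$.
\end{enumerate}
\end{prop}
\begin{proof}
The functor in (b) depends only on the restriction of a sheaf to
$\Bun_a$. By Lemma~\ref{lem:exotic}, we may therefore use the
push-forward from $\cI$ for all $a$ at once.

Evaluating $L$-parameters at $\gamma$ turns an element of $\cC_\sigma$
into an endomorphism of the vector bundle $\chi_0\boxtimes V$ on the
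stack of parameters. The spectral action \cite[Thm.~X.0.1]{FS} applies,
since the dual group has torsion-free fundamental group. It gives a
natural endomorphism of the functor $T_{\chi_0\boxtimes V}$, which is
exact and preserves colimits. This defines the actions for $X_a\times Z$,
compatibly in $m$, and we pass to the limit. The operators commute with
$A_T$, so they lie in the group ring of $A_T$ over the endomorphism ring
for the $X_a$. We apply the augmentation of this group ring.

Part (1) is clear. Part (2) is the compatibility of the construction of
\cite{FS} with tori and parabolic induction \cite[\S\S IX.6--IX.7]{FS}.
For (3), the Weil group acts on $T_{\chi_0\boxtimes V_a}$ through its
tautological action on the vector bundle. The factor coming from
$\chi_0$ is an element of $A_T$, which has augmentation $1$.
\end{proof}

\subsection{An annihilator outside the middle degree}
Suppose that $\ell\notin S$ splits completely in $F$, so that
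$G(\Q_\ell)=\GL_n(\Q_\ell)^\Sigma$, and that $\ell\equiv1\pmod p$. Let $t$
generate a pro-$p$ Sylow subgroup of the inertia group at $\ell$, and let
$\bar t\in\F_\ell^\times$ be its image under class field theory. Put
\[z_\ell=\prod_\alpha\bigl(1-[\alpha(\bar t)]\bigr).\]
The product is over the roots of $\hG$, viewed as coroots of $G$, and
$z_\ell$ lies in the group ring of the diagonal torus over $\F_\ell$.

\begin{prop}\label{prop:kill}
There is an integer $\kappa$, depending only on $n$ and $[F:\Q]$, such
that $z_\ell^\kappa$ kills $H^i(K,\cO/\varpi^m)$ for all $i>0$, all $m$,
and all neat $K$ whose factor at $\ell$ is the pro-$\ell$ Iwahori subgroup.
\end{prop}
\begin{proof}
We may work with $X_a\times Z$. Let $z$ be the excursion operator
$\varphi\mapsto\prod_\alpha(1-\alpha(\varphi(t)))$. It acts on the
pro-$\ell$ Iwahori invariants of any smooth representation as $z_\ell$.
Indeed, both define central elements of the integral Hecke algebra, and
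they agree on irreducible $\Qpbar$-representations.

We claim that $\varphi(t)$ is scalar if $\varphi$ is an irreducible
Weil group representation of dimension at most $n$. As $n<p<\ell$, we can
write $\varphi$ as the induction of a character $\chi$ from an extension
of degree at most $n$, and all conjugates of $t$ lie in the inertia group
of that extension. Its residue degree is less than $p$, so the units of
its residue field have the same $p$-part as $\F_\ell^\times$. Hence $\chi$
takes the same value on all conjugates of $t$, as claimed.

If $b$ is not ordinary, then $J_b$ has a factor $\GL_s(D')$ with $D'$ a
non-commutative division algebra. By the claim, and the agreement of
Fargues--Scholze parameters with the usual ones for such groups
\cite[Thm.~1.0.3]{HKW}, $\varphi(t)$ has a repeated eigenvalue for the
parameter of every irreducible $\Qpbar$-representation of $J_b(\Q_\ell)$.
So $z$ has image zero in the integral Bernstein centre of $J_b$. By
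\cite[Thm.~IX.7.2]{FS} it kills each cohomology group of
$i_b^*Rq_*\Lambda$. By (c), $z^{2d_a+1}$ kills this complex, and hence
the contribution of the stratum $b$ to (b).

The ordinary stratum of the flag variety is a profinite set. The
ordinary Igusa variety is affine, because the ordinary locus is the
non-vanishing locus of the Hasse invariant on a projective variety. So
this stratum contributes only in degrees at most $d_a$. As the number
of strata is bounded, the result follows.
\end{proof}

\section{Detecting torsion in characteristic zero}\label{sec:detect}
The goal of this section is Theorem~\ref{thm:detect}.

\subsection{Preliminaries on complexes}
Fix $d\ge0$ and put $r=2d+1$. Let $\Delta=(\Z/p^N)^r$, with standard
generators $\delta_1,\dots,\delta_r$.

\begin{lemma}\label{lem:depth}
Let $P\in\Z[X^{\pm1}]$ be non-zero mod $p$, and let $N$ be sufficiently
large in terms of $P$, $d$ and $m$. Let $\Gamma$ be a finite group, let
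$C$ be a complex of finite projective $\cO[\Gamma\times\Delta]$-modules in
degrees $[-d,d]$, and let $x$ be an endomorphism of $C$. Suppose that
\begin{enumerate}
\item each $P(\delta_j)$ kills $H^i(C/\varpi^s)$ for all $i\ne0$ and all $s$;
\item $P(\delta_1)x$ kills $H^0(C)[1/p]$.
\end{enumerate}
Then $x$ is null-homotopic on $C\otimes_{\cO[\Delta]}\cO/\varpi^m$.
\end{lemma}
\begin{proof}
Put $f_j=P(\delta_j)$. By (1), $f_j$ kills the torsion in $H^0(C)$, and
the cohomology in positive degrees of both $C$ and its dual. So $f_j^d$
is zero on $\tau_{>0}C$, and is homotopic on $C$ to a chain map $u$ that
vanishes in positive degrees. Dually, it is homotopic to a chain map
$u'$ that vanishes in negative degrees. The composite $uu'$ factors
through the projective module $C^0$, placed in degree zero.

Let $\cE=\Hom^\bullet_{\cO[\Gamma\times\Delta]}(C,C)$, a complex of free
$\cO[\Delta]$-modules in degrees $[-2d,2d]$. The factorisation shows
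that $f_j^{4d}$ kills $H^i(\cE\otimes B)$ for $i\ne0$ and every
$\cO[\Delta]$-module $B$. Since $f_1^2x$ kills $H^0(C)$, it also shows
that $f_1^{2d+2}x=0$ in $H^0(\cE)$.

Put $\Lambda=\cO/\varpi^m$. Choose $h\ge1$ such that $P(1+y)^{4d+2}$
divides $y^h$ in $\Lambda[[y]]$. Take $N$ so large that $(1+y)^{p^N}=1$
in $\Lambda[y]/y^{2h}$. With $\delta_j=1+y_j$ we obtain
$\cO[\Delta]$-modules
\[B_j=\Lambda[y_1,\dots,y_r]/(y_1^h,\dots,y_j^h,y_{j+1}^{2h},\dots,y_r^{2h})\]
and exact sequences
\[0\to B_j\xrightarrow{y_j^h}B_{j-1}\to B_j\to0.\]

We show by descending induction on $j$ that a class
$v\in H^{1-j}(\cE\otimes B_{j-1})$ killed by $y_j^h$ maps to zero in
$H^{1-j}(\cE\otimes B_r)$. As $y_j^hv=0$, the image of $v$ in
$H^{1-j}(\cE\otimes B_j)$ is the boundary of some
$v'\in H^{-j}(\cE\otimes B_j)$. If $j=r$, this group is zero. If $j<r$,
then $y_{j+1}^h$ kills $v'$, so $v'$ vanishes over $B_r$ by induction.
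The displayed sequence remains exact modulo $(y_{j+1}^h,\dots,y_r^h)$,
and its outer terms become $B_r$. Hence $v$ also vanishes over $B_r$.

Taking $j=1$ and $v=x$, and mapping $B_r$ to $\Lambda$, gives the lemma.
\end{proof}

\subsection{Automorphic representations}
From now on we assume one of the following.

\begin{hyp}\label{hyp}
\emph{Irreducible case}: the hypotheses of Theorem~\ref{thmA} hold.
\emph{Regular case}: the hypotheses of Theorem~\ref{thmC} hold.
\end{hyp}

For an irreducible $\Qpbar$-representation $\pi$ of $G(\A^\infty)$, put
\[V_a(\pi)=\Hom_{G(\A^\infty)}\bigl(\pi,\varinjlim_KH^{d_a}(X_a(K)_{\Qbar},\Qpbar)\bigr),
\qquad V(\pi)=\bigoplus_aV_a(\pi).\]

\begin{prop}\label{prop:aut}
Suppose that $V(\pi)\ne0$. There is a semisimple
$\rho_\pi:G_F\to\GL_n(\Qpbar)$ with distinct Hodge--Tate weights and
$\rho_\pi^c\cong\rho_\pi^\vee\otimes\epsilon^{1-n}$. Away from $p$, it is
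unramified where $\pi$ is. At those places, and at the places away from
$p$ where the group is $\GL_n$, it corresponds up to semisimplification
to the base change of $\pi$ twisted by $|\det|^{(1-n)/2}$. Furthermore:
\begin{enumerate}
\item If $\rho_\pi$ is irreducible, then $\dim V_a(\pi)\le\operatorname{rank}V_a$.
\item If $D$ is a division algebra at a finite place not dividing $p$,
and some inertia element away from $p$ has distinct eigenvalues on
$\rho_\pi$, then $\rho_\pi$ is irreducible.
\end{enumerate}
\end{prop}
\begin{proof}
By Matsushima's formula and \cite[\S3.3]{KMSW}, $\pi$ is the finite part
of a constituent of $L^2_\psi$, for an Arthur parameter $\psi$ with
regular integral infinitesimal character. The stabilised trace formula
and \cite[Thm.~5.1.2]{Mok} express the character of $L^2_\psi$ as a
linear combination of endoscopic transfers of stable characters
attached to $\psi$. This identifies the parameter of $\pi$ at the places
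in question. We obtain $\rho_\pi$ by applying \cite[Thm.~2.1.1]{BLGGT} to
twists of the cuspidal constituents of $\psi$.

In (1), $\psi$ is cuspidal. Only the quasi-split inner form contributes,
and with coefficient one. By the local character identities
\cite[Thm.~1.6.1]{KMSW}, $L^2_\psi$ is the multiplicity-free sum of the
products of members of the local $L$-packets. The packet at infinity
consists of $\operatorname{rank}V_a$ discrete series representations,
each with one-dimensional cohomology.

In (2), transfers of functions from the division algebra place have
trace zero on properly induced representations. So $\psi$ is simple,
and its cuspidal constituent is square-integrable at that place. The
condition on inertia forces Arthur's $\SL_2$ to act trivially. Then
$\rho_\pi$ is irreducible by \cite[Cor.~B]{TY}.
\end{proof}

\begin{defn}
We call $\pi$ \emph{large} if the image of $(\rho_\pi^\tau)_\tau$, as a
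homomorphism $G_{\tF}\to\hG^\ad(\Qpbar)$, is Zariski dense.
\end{defn}

\subsection{Auxiliary levels}
Let $Q$ be a finite set of primes outside $S$. An \emph{operator away
from $Q$} is a non-commutative polynomial over $\cO$ in elements of
$\T^{S\cup Q}$, of $G_{\tF}$, and of the algebras $\cC_\sigma$ attached to
Frobenius elements at primes outside $S\cup Q$. Such an operator acts on
each $H^*(K,L)_\m$. It also acts on $V(\pi)$ if $\pi$ is unramified
outside $S\cup Q$.

\begin{theorem}\label{thm:detect}
Let $\cD$ be a finite set of coefficient systems. There is a finite set
$Q$, disjoint from any prescribed finite set of primes, and a finite set
$\cP$ of representations $\pi$ with $V(\pi)\ne0$, such that:
\begin{enumerate}
\item each $\pi\in\cP$ is large and unramified outside $S\cup Q$, and its
eigenvalues for $\T^{S\cup Q}$ lift those given by $\m$;
\item an operator away from $Q$ that kills $V(\pi)$ for all $\pi\in\cP$
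kills $H^*(K,L)_\m$ for all $(K,L)\in\cD$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\nu$ and $N_0$ from Lemma~\ref{lem:nu}. Let $d$ be the maximum of
$1$ and the $d_a$, let $\varpi^m$ kill all the modules $L$, and put
\[P(X)=(X^{p^{N_0}}-1)\prod_\alpha(1-X^{\langle\alpha,\nu\rangle})^{\kappa d}.\]
Choose $N$ as in Lemma~\ref{lem:depth}. Let $Q$ be a disjoint union of
non-empty finite sets $Q_1,\dots,Q_r$ of primes that split completely in
$\tF(\zeta_{p^N})$. There are finitely many Galois extensions $F'/F$ of
degree at most $n!$ unramified outside $S$. For each of them that is not
contained in $\tF(\zeta_{p^N})$, we include in $Q_1$ a prime that does not
split completely in $F'$.

Given $(K,L)\in\cD$, let $K'\subset K$ be the kernel of the action on $L$,
and put $\Gamma=K/K'$. Let $K_0(Q)$ and $K_0'(Q)$ be the subgroups with
Iwahori level at $Q$. For $\ell\in Q_j$, regard $\nu$ as a character of
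the diagonal torus over $\F_\ell$, and compose it with the map
$\F_\ell^\times\to\langle\delta_j\rangle$ sending $\bar t$ to $\delta_j$.
The product of these maps is a surjection $K'_0(Q)\to\Delta$. Call its
kernel $K'_1(Q)$, and let
\[C=\bigoplus_aR\Gamma(X_a(K'_1(Q))_{\Qbar},\cO)[d_a],\]
localised at $\m\cap\T^{S\cup Q}$. It is represented by a complex of
finite projective $\cO[\Gamma\times\Delta]$-modules in degrees $[-d,d]$.

The complex $C/\varpi^s$ is obtained from pro-$\ell$ Iwahori level at the
primes of $Q$ by taking derived coinvariants. So
Proposition~\ref{prop:kill} gives hypothesis (1) of Lemma~\ref{lem:depth}
for $i>0$. Poincar\'e duality, applied before localising, gives it for
$i<0$.

Let $\cP$ consist of the $\pi$ that contribute, for some $(K,L)\in\cD$, to
an eigenspace of $\delta_1$ on $H^0(C)\otimes\Qpbar$ whose eigenvalue
$\zeta$ has order greater than $p^{N_0}$. An operator that kills these
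$V(\pi)$ satisfies hypothesis (2) of Lemma~\ref{lem:depth}. It is
therefore zero in $D((\cO/\varpi^m)[\Gamma])$ at level $K_0'(Q)$.
Tensoring over $\Gamma$ with $L$, it kills the localisation of
$H^*(K_0(Q),L)$. This contains $H^*(K,L)_\m$, because $[K:K_0(Q)]$ is
congruent to a power of $n!$ mod $p$. This proves (2).

It remains to show that each $\pi\in\cP$ is large. At the primes of $Q$,
inertia acts on $\rho_\pi$ through a pro-$p$ group. For $\ell\in Q_1$ the
element $(\rho_\pi^\tau(t))_\tau$ is conjugate to $\nu(\zeta)^{\pm1}$. It
has distinct eigenvalues in each factor, and it commutes with Frobenius
since $\ell\equiv1\pmod{p^N}$. Thus $\rho_\pi$ is irreducible, either
because $\rhobar$ is or by Proposition~\ref{prop:aut}(2).

The Sen operator has distinct eigenvalues, so the identity component of
the monodromy group acts on $\rho_\pi$ without multiplicities. The group
$G_F$ permutes the irreducible summands transitively, say through
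$\Gal(F'/F)\subset S_n$. This group has order prime to $p$, so $F'/F$ is
unramified outside $S$. At a place above $Q_1$, each summand is a sum of
eigenlines of $t$, and so is preserved by Frobenius. By the choice of
$Q_1$ we get $F'\subset\tF(\zeta_{p^N})$, and hence
$F'\subset\tF(\zeta_p)$. Either case of Hypothesis~\ref{hyp} now forces
$F'=F$. So the identity component acts irreducibly, and
Lemma~\ref{lem:nu} applies.
\end{proof}

\section{Comparison of signatures}\label{sec:main}
Until further notice we fix $\cD$, $Q$ and $\cP$ as in
Theorem~\ref{thm:detect}.

\subsection{The operators in characteristic zero}
The first lemma uses the congruence relation in the same way as
\cite[\S4.1]{EG} and \cite{Nek}.

\begin{lemma}\label{lem:galois}
If $\pi\in\cP$ and $V_a(\pi)\ne0$, then $V_a(\pi)\cong r_a(\rho_\pi)$ as a
representation of $G_{\tF}$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:ops} and the Cayley--Hamilton theorem at the
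primes that split in $\tF$. By Chebotarev, the characteristic polynomial
of $r_a(\rho_\pi)(\gamma)$ kills $\gamma$ on $V_a(\pi)$ for all
$\gamma\in G_{\tF}$. Let $Y$ be an irreducible constituent, and let $H$ be
the Zariski closure of the image of $G_{\tF}$ in $\GL(V_a)\times\GL(Y)$.
Every eigenvalue of an element of $H$ on $Y$ is then an eigenvalue on
$V_a$.

The kernel of $H\to\GL(V_a)$ is thus normal and unipotent, so it is
trivial. As $\pi$ is large, $H$ is generated by scalars and the image of
$\SL_n^\Sigma$. The scalars act on $Y$ as they do on $V_a$, and the
weights of $\SL_n^\Sigma$ on $Y$ are weights of the minuscule
representation $V_a$. Hence $Y\cong r_a(\rho_\pi)$, and
Proposition~\ref{prop:aut}(1) shows that $Y=V_a(\pi)$.
\end{proof}

For a Frobenius element $\gamma$ at $\ell\notin S\cup Q$, with $\sigma$ and
$f$ as before, let $g_\pi\in\hG\sigma$ be the Satake parameter of $\pi$.
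Then $g_\pi^f$ is conjugate to the semisimple part of
$\ell^{f(1-n)/2}(\rho_\pi^\tau(\gamma^f))_\tau$. We call $\gamma$
\emph{general} if $g_\pi$ is general, in the sense of
Definition~\ref{def:general}, for all $\pi\in\cP$.

\begin{lemma}\label{lem:general}
General Frobenius elements are dense in $G_\Q$. Suppose that $\gamma$ is
general, that $\pi\in\cP$, and that $V_a(\pi)\neq0$.
\begin{enumerate}
\item As a $\cC_\sigma$-module, $V(\pi)\cong\bigoplus_\lambda V[\lambda]^{m_\lambda}$.
Here the $V[\lambda]$ are the eigenspaces on $V\otimes\Qpbar$ of the
centraliser of $g_\pi$, and $x$ acts on them as $x(g_\pi)$. We have
$m_\lambda=1$ if $\lambda$ occurs in $V_a$.
\item If $x\in1_a\cC_\sigma1_a$ and $x(g_\pi)$ is scalar on each
$1_aV[\lambda]$, then $x(g_\pi)$ is a polynomial in $g_\pi^f$, and $x$ acts
on $V_a(\pi)$ as the same polynomial in $\ell^{-fd_a/2}\gamma^f$.
\end{enumerate}
\end{lemma}
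\begin{proof}
By conjugate self-duality, the projectivisation of $(\rho_\pi^\tau)_\tau$
extends to a homomorphism $G_\Q\to\hG^\ad\rtimes\Gal(\tF/\Q)$. As $\pi$ is
large, any non-empty open set of elements above $\sigma$ has Zariski
dense image in $\hG^\ad\sigma$. So the preimage of the set $U_\sigma$ of
Lemma~\ref{lem:open} is open and dense among the elements above $\sigma$.
Intersecting over $\pi\in\cP$ and applying Chebotarev gives the first
claim.

By Proposition~\ref{prop:ops}(2), $\cC_\sigma$ acts on $V(\pi)$ through
restriction to the orbit of $g_\pi$, that is, through
$\prod_\lambda\End(V[\lambda])$. This gives the decomposition in (1). The
characters $\lambda$ occurring in $V_a$ take distinct values on $g_\pi^f$.
The remaining claims therefore follow from
Proposition~\ref{prop:ops}(3) and Lemma~\ref{lem:galois}.
\end{proof}

\subsection{Linking signatures}\label{subsec:link}
Call two admissible signatures \emph{adjacent} if they differ by $\pm2$
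at a single place, or by $\pm1$ at each of exactly two places.

Any two admissible signatures are joined by a chain of adjacent ones.
This is clear if $D$ is a division algebra. Otherwise, suppose that
$a_{\tau_0}\in\{0,n\}$ and $\tau_1\ne\tau_0$. We can reduce $a_{\tau_1}$ to
$0$ or $1$, and then to $0$ by at most one step involving $\tau_0$. Doing
this at most twice, we arrange that $a$ vanishes at any prescribed
place. The admissible signatures that vanish at that place are clearly
joined to one another.

We now write down some elements of $\cC_\sigma$. Put
$V_{c\tau}=V_\tau^\vee$ for $\tau\in\Sigma$. The sum of the $V_\tau$ over
all embeddings of $F$ is a representation of ${}^LG$, so $g\in\hG\sigma$
gives isomorphisms $V_\tau\to V_{\sigma\tau}$.

Take $\sigma=c$, fix $\tau$, and let $b:V_\tau^\vee\to V_\tau$ be the
isomorphism given by $g$. Put $u=b\,{}^tb^{-1}$. This is $(-1)^{n-1}$
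times the $\tau$-component of $g^2$. So at $g_\pi$ it has the eigenvalues
of $(-\ell)^{1-n}\rho_\pi^\tau(\gamma^2)$. For semisimple $g$ there is a
basis in which
\[b=\sum_{1\le s\le n/2}(u_se_s\otimes e_{-s}+e_{-s}\otimes e_s)+e_0\otimes e_0,\]
the last term being present only for odd $n$. For $h\in\cO[X]$, let $x_h$
be exterior multiplication by $h(u+u^{-1})(b-{}^tb)$, and let $y_h$ be
contraction with $(b^{-1}-{}^tb^{-1})h(u+u^{-1})$. In the above basis,
these two tensors are
\begin{equation}\label{eq:tensors}
\sum_sh(u_s+u_s^{-1})(u_s-1)\,e_s\wedge e_{-s},\qquad
\sum_sh(u_s+u_s^{-1})(1-u_s^{-1})\,e_s^\vee\wedge e_{-s}^\vee.
\end{equation}

\begin{lemma}\label{lem:link}
If $a$ and $a'$ are adjacent, then there are a general $\gamma$ and
elements $x\in1_{a'}\cC_\sigma1_a$ and $y\in1_a\cC_\sigma1_{a'}$ such that
$(yx)(g_\pi)$ has a unit eigenvalue for every $\pi\in\cP$.
\end{lemma}
\begin{proof}
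The statement is symmetric in $a$ and $a'$. We use the following fact.
On the exterior algebra of a symplectic space of dimension $2s$,
multiplication by the symplectic tensor and contraction with its
inverse generate an action of $\mathfrak{sl}_2$ with highest weights at
most $s$. Their composite is diagonalisable, and it is non-zero
wherever the multiplication is. Its non-zero eigenvalues are, up to
sign, products of two integers in $[1,s]$. They are units if $s<p$.

Suppose first that $a'-a$ is $1$ at $\tau$ and at $\tau'$. Choose $\sigma$
with $\sigma c\tau'=\tau$. Then $g$ gives a non-degenerate tensor in
$V_\tau\otimes V_{\tau'}$, and we apply the fact to
$V_\tau\oplus V_{\tau'}$, with any general $\gamma$ above $\sigma$. If
instead $a'-a$ is $-1$ at $\tau'$, we replace $\tau'$ by $c\tau'$, using
$\wedge^jV_{\tau'}\cong\wedge^{n-j}V_{\tau'}^\vee\otimes\det$.

Suppose now that $a'-a$ is $2$ at $\tau$. We can choose a general $\gamma$
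above $c$ such that $(-\ell)^{1-n}\rhobar^\tau(\gamma^2)$ is not unipotent.
In the regular case we take $\gamma$ close to $\gamma_0$. In the
irreducible case we apply Lemma~\ref{lem:square} to
$\rhobar^\tau(G_{\tF(\zeta_p)})$, and take $\gamma\in G_{\tF(\zeta_p)}c$, so
that $\ell\equiv-1\pmod p$. Choose $h$ such that $(X-2)h(X)$ takes the
value $1$ at $\bar u_s+\bar u_s^{-1}$ whenever $\bar u_s\ne1$. By
\eqref{eq:tensors}, the reductions of $x_1(g_\pi)$ and $y_h(g_\pi)$ are
the two operators above for the span of the $e_{\pm s}$ with
$\bar u_s\ne1$. This span is non-zero and $a_\tau\le n-2$, so
$x=x_1$ and $y=y_h$ have the required property.
\end{proof}

\begin{cor}\label{cor:all}
We have $V_a(\pi)\cong r_a(\rho_\pi)$ for all $\pi\in\cP$ and all
admissible $a$.
\end{cor}
\begin{proof}
Suppose that $V_a(\pi)\ne0$ and that $a'$ is adjacent to $a$. By
Lemmas~\ref{lem:link} and~\ref{lem:general}(1), $yx$ has a unit
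eigenvalue on $V_a(\pi)$, so $V_{a'}(\pi)\ne0$. Now apply
Lemma~\ref{lem:galois}.
\end{proof}

\subsection{An order and its idempotents}\label{subsec:order}
Let $R\subset\prod_{\pi\in\cP}\End(V(\pi))$ be the image of all operators
away from $Q$, and let $\T_Q\subset R$ be the image of $\T^{S\cup Q}$. The
operators preserve integral cohomology, so $R$ is a finite
$\cO$-algebra. The subring $\T_Q$ is central, and local with residue
field $k$. (If $\cP$ is empty, all the modules below are zero.) By
Theorem~\ref{thm:detect}, $R$ acts naturally on $H^*(K,L)_\m$ for
$(K,L)\in\cD$.

By a \emph{constituent} we mean a Jordan--H\"older factor, over
$\overline\F_p$, of the reduction of an $R$-stable lattice in some
$V(\pi)$. Every simple $R$-module occurs in a constituent, because $R$
acts faithfully on $\bigoplus V(\pi)$. Hence two idempotents $e,e'$ with
the same rank on every constituent satisfy $Re\cong Re'$. In that case
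there are $v\in e'Re$ and $v'\in eRe'$ with $v'v=e$ and $vv'=e'$, and we
call $e$ and $e'$ \emph{equivalent}.

For $A\in\End(V_\tau)$, write $\partial_\tau(A)$ for its action on $V$ as
an element of the Lie algebra of $\hG$. Let $\gamma\in G_{\tF}$ be general,
and let $\partial_{\tau,\gamma}\in R$ be the image of the element
$g\mapsto\ell^{(n-1)/2}\partial_\tau(g_\tau)$ of $\cC_1$. The weights of
$V_a$ have multiplicity one. So Lemma~\ref{lem:general}(2) shows that,
under any isomorphism as in Corollary~\ref{cor:all},
\begin{equation}\label{eq:lie}
\partial_{\tau,\gamma}\text{ acts on }V_a(\pi)\text{ as }\partial_\tau(\rho_\pi^\tau(\gamma)).
\end{equation}
These operators let us handle the case where $r_a(\rhobar)$ is reducible.

\subsection{The irreducible case}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\T_\cD$ be the image of $\T^S$ acting on
$\bigoplus_\cD H^*(K,L)_\m$. It is a finite ring, so it is generated by
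the Hecke operators at finitely many primes. We choose $Q$ to avoid
these primes. Then Theorem~\ref{thm:detect} gives a surjection
$\T_Q\to\T_\cD$.

By \cite{Car}, the $\rho_\pi$ come from a representation
$\rho_Q:G_F\to\GL_n(\T_Q)$. Its image over $\T_\cD$ is determined up to
conjugacy by its traces. It is therefore independent of $Q$, and so is
unramified outside $S$ with the expected characteristic polynomials.
The limit over $\cD$ gives $\rho$. After conjugating $\rho_Q$, we may
assume that $\rho$ and $\rho_Q$ agree over $\T_\cD$.

By Corollary~\ref{cor:all}, the algebra $E_a=\End_{\T_Q}(r_a(\rho_Q))$
embeds in $\prod_\pi\End(V_a(\pi))$. By \eqref{eq:lie} it contains the
elements $1_a\partial_{\tau,\gamma}$. The matrices $\rhobar^\tau(\gamma)$
span $M_n(k)$, and $V_a\otimes k$ is an absolutely irreducible module for
the Lie algebra of $\hG$. By Nakayama's lemma these elements generate
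$E_a$ over $\T_Q$. Thus $\prod_aE_a\subset R$, and the image in $R$ of any
$\gamma\in G_{\tF}$ is $(r_a(\rho_Q)(\gamma))_a$.

Choose an idempotent $e_a\in E_a$ of rank one. The reduction of
$V_a(\pi)$ is a simple $E_a$-module. So exactly one constituent $Y$ of
$V(\pi)$ has $1_aY\ne0$. The rank of $e_a$ is one on $Y$ and zero on the
others. Let $a'$ be adjacent to $a$. The element $yx$ of
Lemma~\ref{lem:link} has a unit eigenvalue on $V_a(\pi)$, so it is
non-zero on $Y$. Therefore $1_{a'}Y\ne0$, and $e_a$ and $e_{a'}$ have the
same rank on every constituent.

All the $e_a$ are thus equivalent. Choosing equivalences with one fixed
$e_a$, we extend the inclusion of $\prod_aE_a$ to a $\T_Q$-algebra
homomorphism
\[\End_{\T_Q}\Bigl(\bigoplus_ar_a(\rho_Q)\Bigr)\to R.\]

It follows that $E=\End_{\T_\m}(\bigoplus_ar_a(\rho))$ acts naturally on
$H^*(K,L)_\m$ for $(K,L)\in\cD$. The action preserves the grading and
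extends the actions of $\T_\m$, of $G_{\tF}$ and of the $1_a$. Each
$H^*(K,L)_\m$ is finite, so it carries only finitely many such actions.
By compactness, there is a natural choice for all coefficient systems
at once. Morita equivalence now gives the theorem, with
\[M^i(K,L)=\Hom_E\Bigl(\bigoplus_ar_a(\rho),H^i(K,L)_\m\Bigr).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We have $d_a\equiv(n-1)\sum a_\tau\pmod2$. So if $d_a$ is even, there is
an admissible $a_0$ with all its entries in $\{0,n\}$. Then $X_{a_0}(K)$
is the finite double coset space of a definite group, and
$r_{a_0}(\rho)$ has rank one. Theorem~\ref{thmA} for $a_0$ shows that
$M^i=0$ for $i\ne0$, and that $M^0(K,L)\cong\cS(K,L)_\m$ naturally. For
completed cohomology, take $L=\cO/\varpi^m$ and pass to the limit over
$K_p$ and then over $m$.
\end{proof}

\subsection{The regular case}

\begin{proof}[Proof of Theorem~\ref{thmC}]
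Choose $Q$ as in the proof of Theorem~\ref{thmA}, so that the action of
$R$ commutes with $\T^S$. There is only one $\tau$, which we omit.

Fix a general $\gamma$ close to $\gamma_0$, and use the notation of
\S\ref{subsec:link}. The residual eigenvalues $\bar u_s^{\pm1}$ are
distinct, and so are different from $\pm1$. The characters $\lambda$ are
indexed by vectors $(\lambda_s)$ with entries in $\{0,\pm1\}$. The space
$V[\lambda]$ has a basis consisting of a fixed monomial multiplied by
arbitrary products of the $e_s\wedge e_{-s}$ with $\lambda_s=0$. By
Lemma~\ref{lem:general} and Corollary~\ref{cor:all},
$V(\pi)\cong\bigoplus_\lambda V[\lambda]$ as a $\cC_c$-module.

By \eqref{eq:tensors}, suitable $x_h$ and $y_h$ reduce to multiplication
by, and contraction with, any single $e_s\wedge e_{-s}$. So each
$V[\lambda]$ has irreducible reduction as a $\cC_c$-module.

For $m\ge1$, the element $z_m=\partial(u^m-u^{-m})$ of $\cC_c$ acts on
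$V[\lambda]$ by the scalar $\sum_s\lambda_s(u_s^m-u_s^{-m})$. By linear
independence of characters, the reductions of these scalars determine
$\lambda$. We say that $\lambda$ \emph{occurs} in a module if this system
of residual eigenvalues does. Then each $\lambda$ occurs in exactly one
constituent of $V(\pi)$.

By Lemma~\ref{lem:general}(2), $z_m$ acts on $r_a(\rho_\pi)$ by the same
formula, with $u$ replaced by $(-\ell)^{1-n}\rho_\pi(\gamma^2)$. Let
$R'\subset R$ be generated by $\T_Q$, $G_F$, the $1_a$, the $z_m$ and the
operators \eqref{eq:lie}. All these generators act by explicit formulas
in $\rho_\pi$. Reducing a stable lattice in $\rho_\pi$, we find that the
$R'$-composition factors of the reduction of $V(\pi)$ are the modules
\[Y_\ba=\bigotimes_j\wedge^{a_j}\rhobar_j\otimes\omega^{a(a-1)/2},
\qquad \ba=(a_j),\quad a=\textstyle\sum_ja_j\text{ admissible},\]
each occurring once. The image of $\rhobar$ spans
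$\prod_j\End(\rhobar_j)$. So by \eqref{eq:lie} the $Y_\ba$ are absolutely
simple, and they are distinct since the identity of $\rhobar_j$ acts on
$Y_\ba$ as $a_j<p$. Let $e_\ba\in R'$ be an idempotent of rank one on
$Y_\ba$ and of rank zero on the others.

Suppose that $\bb=\ba+[j]+[j']$. There is an $s$ such that, up to
exchanging them, $\bar u_s$ is an eigenvalue on $\rhobar_j$ and
$\bar u_s^{-1}$ is an eigenvalue on $\rhobar_{j'}$. (If $j=j'$, this uses
$\dim\rhobar_j\ge2$.) Some monomial of $Y_\ba$ involves neither of the two
corresponding eigenvectors. Multiplying it by both gives a monomial of
$Y_\bb$ with the same $\lambda$. So $Y_\ba$ and $Y_\bb$ lie in the same
constituent of each $V(\pi)$, and $e_\ba$ and $e_\bb$ are equivalent in $R$.

Any two multi-indices with the same class $\theta$ are joined by such
steps. Hence $M^i_\theta(K,L)=e_\ba H^i(K,L)_\m$ depends, up to natural
isomorphism, only on the class $\theta$ of $\ba$. In $R'$, the idempotent
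$1_a$ is a sum of orthogonal idempotents, of which $\dim Y_\ba$ are
equivalent to $e_\ba$ for each $\ba$ with sum $a$. This gives the required
isomorphism. The multiplicity of $Y_\ba$ in the $R'$-module
$H^i(K,L)_\m$ is the length of $e_\ba H^i(K,L)_\m$, which gives the
formula in the Grothendieck group. We pass from $\cD$ to all coefficient
systems by compactness, as before.
\end{proof}

\begin{cor}
In Theorem~\ref{thmC}, if $r_a(\rhobar)_\theta\ne0$ for an admissible $a$,
then $M^i_\theta=0$ for $|i|>a(n-a)$. In particular, the part with
$\theta=0$ lies in the middle degree for every signature.\qed
\end{cor}

\section{Some group theory}\label{sec:group}
We prove the three lemmas used above. Algebraic groups in this section
are over $\Qpbar$.

\subsection{Recognising large subgroups}

\begin{lemma}\label{lem:nu}
There are a primitive cocharacter $\nu$ of $\hT$, orthogonal to no root,
and an integer $N_0$ with the following property. Let $\zeta$ be a root of
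unity of order greater than $p^{N_0}$. Then $\nu(\zeta)$ has distinct
eigenvalues in each factor. Moreover, let $H\subset\hG^\ad$ be a closed
subgroup containing a conjugate of $\nu(\zeta)$, such that $H^\circ$ is
irreducible in each factor. Then $H=\hG^\ad$.
\end{lemma}
\begin{proof}
Such an $H^\circ$ is reductive with trivial centraliser. So it is
semisimple, and has finite index in its normaliser. There are finitely
many conjugacy classes of connected semisimple subgroups of $\hG^\ad$.
The proper ones have smaller rank, since in type A a connected reductive
subgroup of full rank is a Levi subgroup. So there is a finite set $\Xi$
of non-trivial characters of $\hT^\ad$ such that every element of
$\hT^\ad$ conjugate into a proper $H$ as above is killed by a member of
$\Xi$. Add the roots to $\Xi$, and choose $\nu$ and $N_0$ with
$0<|\langle\xi,\nu\rangle|\le p^{N_0}$ for all $\xi\in\Xi$.
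\end{proof}

\subsection{General elements}
Let $\sigma\in\Gal(\tF/\Q)$ have order $f$.

\begin{defn}\label{def:general}
A semisimple element $g\in\hG\sigma$ is \emph{general} if:
\begin{enumerate}
\item its orbit is a scheme-theoretic fibre of
$\hG\sigma\to\hG\sigma/\!/\hG$, and its centraliser $Z_g$ is conjugate to
$\hT^\sigma$;
\item distinct characters of $Z_g$ occurring in the same $V_a$ take
distinct values on $g^f$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:open}
There is a dense open $U_\sigma\subset\hG^\ad\sigma$ such that a
semisimple $g\in\hG\sigma$ is general whenever $g^f$ has the same image in
$\hG^\ad/\!/\hG^\ad$ as the $f$th power of an element of $U_\sigma$.
\end{lemma}
\begin{proof}
Every semisimple element is conjugate to some $s\sigma$ with $s\in\hT$,
and (1) holds for $s$ in a dense open set. The elements $(s\sigma)^f$
map onto $(\hT^\ad)^\sigma$, which is connected because $\sigma$ permutes
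the simple roots. Two weights of $V_a$ differ by a character of
$\hT^\ad$. So (2) also holds on a dense open set.

Both conditions are invariant under the centre. They therefore hold
outside a proper closed subset $B$ of $\hG^\ad\sigma/\!/\hG^\ad$. The $f$th
power map from this quotient to $\hG^\ad/\!/\hG^\ad$ is finite, since the
norm map on the $\sigma$-coinvariants of $\hT^\ad$ has finite kernel. So
the preimage of the image of $B$ is still a proper closed subset. Let
$U_\sigma$ be the preimage of its complement.
\end{proof}

\subsection{Squares in an outer coset}

\begin{lemma}\label{lem:square}
Let $H\subset\GL_n(\overline\F_p)$ be finite and irreducible, with
$2\le n<p$, and let a group $\{1,c\}$ of order two act on $H$. Then some
element of $Hc\subset H\rtimes\{1,c\}$ has a square that is not unipotent.
\end{lemma}
\begin{proof}
Suppose not. Then every element of $Hc$ of order prime to $p$ is an
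involution. Let $P$ be a Sylow $q$-subgroup of $H$, with $q\ne p$. By the
Frattini argument, some element of $Hc$ normalises $P$. Let $s$ be any
such element, and write $s=s_0s_p$ as the product of its prime-to-$p$ and
$p$-parts. Then $s_p\in H$, and every element of $Ps_0$ is an involution.
So $s_0$ inverts $P$, and $P$ is abelian.

The element $s_p$ permutes the at most $n$ characters of $P$ occurring in
$\overline\F_p^{\,n}$. As $p>n$, it fixes them, and so it centralises $P$.
Thus every such $s$ inverts $P$, and hence $N_H(P)$ centralises $P$. By
Burnside's transfer theorem, $H$ has a normal $q$-complement.

The intersection of these complements over all $q\ne p$ is a normal
$p$-subgroup with abelian quotient. It is trivial since $H$ is
irreducible. So $H$ is abelian, contradicting $n\ge2$.
\end{proof}

\end{document}
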